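# Exact superfluid weight of interacting electrons in flat bands

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peotta and Törmä predicted from mean-field theory that attracting electrons in a flat band superconduct, with a superfluid weight given by the quantum metric and bounded below by the Chern number. We prove this for the exact many-body ground state, in the thermodynamic limit at fixed magnetic flux, when the Hubbard interaction is projected onto any irreducible band with uniform pairing. We then remove the projection. For the full attractive Hubbard model on a bipartite lattice with an isolated irreducible flat band, we prove at fixed weak coupling that the superfluid weight is positive, that it has the geometric value up to a relative error $O(U)$, and that flux is quantized in units of $h/2e$. This second result does not require uniform pairing, and it applies to the dimerized Lieb lattice. The proofs use a quantitative form of the sum-of-squares and irreducibility argument of Becker, Lin and Stubbs.

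## 1. Introduction

Superconductivity in flat bands has been studied intensively since its observation in magic angle graphene [C]. A superconductor is characterized by its response to magnetic flux [BY, SWZ]. On a torus of side $L$ threaded by fluxes $\Phi\in\mathbb R^d$, in units where $h/e=2\pi$, its ground state energy should satisfy

$$E(\Phi)-E(0)\sim \tfrac12L^{d-2}\min_{m\in\mathbb Z^d}(\Phi-\pi m)\cdot D(\Phi-\pi m). \tag{1.1}$$

The positive matrix $D$ is the superfluid weight, and the period $\pi$ expresses flux quantization in units of $h/2e$. It matters that $L\to\infty$ at fixed $\Phi$. The finite-volume curvature at $\Phi=0$ is the Drude weight, which is positive even for free electrons [SWZ].

In one-band BCS theory, $D$ is inversely proportional to the band mass and vanishes for a flat band. Peotta and Törmä [PT] predicted instead that $D$ is proportional to the attraction times the quantum metric of the band, and hence is bounded below by the Chern number. The prediction was applied to the Lieb lattice in [J]. It was refined in [Hu], where the metric is minimized over the positions of the orbitals.

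Several results go beyond mean-field theory. For the projected interaction, the BCS state is an exact ground state at zero flux [TPTH], and the mass of a single pair is known [He]. Optical sum rules bound $D$ from above [VHR, MC]. Gao, Han and Khalaf [GHK] computed lower bounds on finite lattices by semidefinite programming and found agreement with the variational value. For unprojected bipartite models, Lieb's theorem [L] implies off-diagonal long-range order [SQ], but does not give (1.1). We know of no earlier proof of (1.1), or of $D>0$ in this sense, for a Hubbard model at positive density in $d\ge2$. The difficulty is to bound an extensive energy from below with an error $o(L^{d-2})$.

Our starting point is the work of Becker, Lin and Stubbs [BLS] on the insulating states of magic angle graphene. They consider a flat-band interacting (FBI) Hamiltonian, which is a sum of squares of non-commuting projected densities. A sum rule shows that every square annihilates a pseudospin ferromagnet. The absence of common invariant subspaces for the form factors then forces ferromagnetism locally, and this is propagated along paths. We turn these steps into inequalities, uniform in the volume, and apply them to states of positive energy.

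### 1.1. Notation

Operators on Fock space carry a hat, and $d\Gamma(a)$ is the second quantization of $a$. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm. The constants $C,c>0$ are independent of $L$ and of the attraction $U$, and $L$ is always large. The flat band has $M$ states per cell and spin, $N=ML^d$, and $\nu\in[0,1]$ is its filling.

### 1.2. Main results

In (2.4) we associate with the band a positive definite quadratic form $Q$ on $\mathbb R^d$.

**Result 1** (Informal version of Theorem 1). *The FBI Hamiltonian with coupling $U$ satisfies (1.1) near every point of $\pi\mathbb Z^d$, with $q\cdot Dq=8U\nu(1-\nu)Q(q)$. For isotropic bands in $d\le 4$, this holds for all $\Phi$.*

**Result 2** (Informal version of Theorem 2). *The same holds, up to a factor $1+O(U)$, for the unprojected attractive Hubbard model on a bipartite lattice in $d\le3$.*

**Result 3** (Informal version of Corollary 3 and Theorem 4). *Under uniform pairing, $Q$ is a multiple of the minimal quantum metric, and the Chern number bound holds. Result 2 applies to the dimerized Lieb lattice.*

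### 1.3. Discussion and open questions

Under uniform pairing, the value of $D$ is the one predicted in [PT, Hu], and our trial state is a number-projected BCS state. What is new is the matching lower bound at fixed flux in infinite volume, and the control of the remote bands at fixed $U$.

Result 2 uses the exact pseudospin symmetry of bipartite models. Our assumptions then force the Chern number to vanish, so the Chern bound has content only for the projected model. Unprojected non-bipartite models and positive temperature remain open. For strongly anisotropic $Q$ and $\Phi$ far from $\pi\mathbb Z^d$, our upper and lower bounds are both of order $L^{d-2}$ but need not coincide.

### 1.4. Organization

- Section 2 defines the models and the form $Q$.
- Section 3 describes their symmetries.
- Section 4 proves the basic estimates for the FBI Hamiltonian.
- Section 5 states the main theorems, and Sections 6 and 7 prove them.
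- Section 8 contains the applications, and Appendix A the locality estimates.

## 2. The Hubbard and Flat-Band Interacting Hamiltonians

### 2.1. Notational setup

The sites are $x=(r_x,\alpha_x)\in\mathcal X=\mathbb Z^d\times\{1,\dots,n\}$, and $|x-y|=|r_x-r_y|_\infty$. An operator on $\ell^2(\mathcal X)$ is *periodic* if it commutes with translations and its kernel decays exponentially.

Let $\Lambda$ be a fundamental domain for $L\mathbb Z^d$. For $\theta\in\mathbb R^d$, let $\ell^2_\theta$ be the space of functions with $f(x+Lm)=e^{i\theta\cdot m}f(x)$, with the norm of $\ell^2(\Lambda)$. Let $\delta^\theta_x\in\ell^2_\theta$ equal $1$ at $x$ and vanish off $x+L\mathbb Z^d$.

An exponentially decaying kernel with $Z_{x+a,y+a}=e^{iq\cdot a}Z_{xy}$ maps $\ell^2_\theta$ to $\ell^2_{\theta+Lq}$. This action respects products and adjoints, and Schur's test bounds its norm uniformly in $L$.

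Let $P$ be a periodic orthogonal projector of Bloch rank $M\ge1$. Put $\kappa_x=P_{xx}$ and $\mathcal X_0=\{x:\kappa_x>0\}$. The *form factors* are $p_x=P|x\rangle\langle x|P$.

**Assumption 1** (Irreducibility). The graph on $\mathcal X_0$ that joins $x$ and $y$ when $P_{xy}\ne0$ is connected.

This is Mielke's condition [M]. It says that the form factors have no nontrivial common invariant subspace in $\operatorname{ran}P$, and it replaces the non-degeneracy condition of [BLS].

**Assumption 2** (Bipartite hopping). We have $d\le3$, and $P$ projects onto the kernel of a periodic Hermitian operator $h$ whose only spectrum in $(-\Delta,\Delta)$ is $0$. There is a sign $\varepsilon_x=\pm1$, depending only on $\alpha_x$, with $\varepsilon h\varepsilon=-h$.

### 2.2. The Hamiltonians

On the Fock space of $\ell^2_\Phi\oplus\ell^2_\Phi$, the attractive Hubbard Hamiltonian is

$$\hat H(\Phi)=d\Gamma(h\oplus\bar h)-U\sum_{x\in\Lambda}(\hat n_{x\uparrow}-\tfrac12)(\hat n_{x\downarrow}-\tfrac12),\qquad U>0. \tag{2.1}$$

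For real $h$ this is the usual spin-independent model. Let $P_\pm$ be the positive and negative spectral projectors of $h$, and let $N_-$ be the rank of $P_-$ on $\ell^2_\Phi$. We write $E(j,\Phi)$ for the ground state energy with $2N_-+j$ electrons.

On the Fock space of $P\ell^2_\Phi\oplus\bar P\ell^2_\Phi$, let $\hat n^P_{x\sigma}$ be the second quantization of the compressed site projector. The FBI Hamiltonian is

$$\hat H_{FBI}(\Phi)=\frac12\sum_{x\in\Lambda}\hat\rho_x^2,\qquad \hat\rho_x=\hat n^P_{x\uparrow}-\hat n^P_{x\downarrow}. \tag{2.2}$$

Its ground state energy with $j$ electrons is $e(j,\Phi)$.

*Uniform pairing* means that $\kappa_x=\kappa$ on $\mathcal X_0$. In that case the projected Hubbard interaction $-U\sum_x\hat n^P_{x\uparrow}\hat n^P_{x\downarrow}$ equals $U\hat H_{FBI}-U\kappa j/2+O(e^{-cL})$, as in [TPTH].

### 2.3. The geometric form

Let $B=\sum_x\kappa_xp_x$. Then $B\ge cP$. Since the Bloch matrices are analytic in a strip, a contour integral gives $|(Pe^{-tB})_{xy}|\le Ce^{-ct-c|x-y|}$. Define

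$$J_{xy}=2\kappa_x\kappa_y\int_0^\infty|(Pe^{-tB})_{xy}|^2\,dt, \tag{2.3}$$

$$Q(q)=\min_{\chi\in\mathbb R^n}\ \frac12\sum_{x:\,r_x=0}\ \sum_yJ_{xy}\big(q\cdot(r_x-r_y)+\chi_{\alpha_x}-\chi_{\alpha_y}\big)^2. \tag{2.4}$$

We have $J_{xy}>0$ whenever $P_{xy}\neq0$. If $Q(q)=0$, Assumption 1 makes $q\cdot r_x+\chi_{\alpha_x}$ constant on $\mathcal X_0$, so $q=0$. Thus $Q$ is positive definite.

## 3. Symmetries and the Sum Rule

We apply Shiba's particle–hole transformation [S]. For $f\in\ell^2_{-\Phi}$, the new creation operator $\hat c_\downarrow^\dagger(f)$ is the old $\hat c_\downarrow(\varepsilon\bar f)$. If only Assumption 1 is made, we take $\varepsilon=1$. **All operators in Sections 3, 4, 6 and 7 are written in the new variables.**

Put $\Phi_\uparrow=\Phi$ and $\Phi_\downarrow=-\Phi$. The flat-band space becomes $\mathcal W=P\ell^2_{\Phi_\uparrow}\oplus P\ell^2_{\Phi_\downarrow}$. Let $e_x^\sigma=P\delta_x^{\Phi_\sigma}$ and $p_x^\sigma=|e_x^\sigma\rangle\langle e_x^\sigma|$. On $\mathcal W$ we write $p_x=p_x^\uparrow\oplus p_x^\downarrow$. Then

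$$\hat\rho_x=d\Gamma(p_x)-\operatorname{tr}p_x^\downarrow,\qquad \operatorname{tr}p^\sigma_x=\kappa_x+O(e^{-cL}). \tag{3.1}$$

A flat-band state with $k_\uparrow$ and $k_\downarrow$ electrons now has $k_\uparrow$ and $N-k_\downarrow$ particles.

Under Assumption 2, the Hubbard Hamiltonian becomes

$$\hat H=d\Gamma(h\oplus h)+U\sum_r\hat V_r,\qquad \hat V_r=\sum_{x:\,r_x=r}(\hat n_{x\uparrow}-\tfrac12)(\hat n_{x\downarrow}-\tfrac12).$$

Write $d\Gamma(h\oplus h)=E_-(\Phi)+\hat H_{ex}$, where $E_-(\Phi)$ is the energy of the filled negative bands. Since $hP_-$ is periodic, $E_-(\Phi)=E_-(0)+O(e^{-cL})$. The kernel of $\hat H_{ex}\ge0$ is the Fock space of $\mathcal W$. Put $\hat F_r=\frac12\sum_{r_x=r}\hat\rho_x^2$.

At $\Phi=0$ all these operators commute with the $SU(2)$ rotations of the index $\sigma$, which we call pseudospin. Let $\Omega\in\ker\hat H_{ex}$ be the Slater determinant whose flat band is full for $\uparrow$ and empty for $\downarrow$.

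**Lemma 3.1.** *Let $\Phi=0$. Then $\hat\rho_x\Omega=0$ for all $x$. The compression of $\hat V_r$ to $\ker\hat H_{ex}$ is $\hat F_r$ plus a constant.*

*Proof.* The first claim follows from (3.1). Since $\varepsilon P_+\varepsilon=P_-$, we have the sum rule $\|P_-\delta^0_x\|^2=\frac12(1-\operatorname{tr}p_x^\sigma)$. Hence $\hat n_{x\sigma}-\frac12$ compresses to $\hat y_\sigma=d\Gamma(p_x^\sigma)-\frac12\operatorname{tr}p_x^\sigma$, whose square is a scalar. The compression factorizes over $\sigma$, and $2\hat y_\uparrow\hat y_\downarrow=\hat\rho_x^2-\hat y_\uparrow^2-\hat y_\downarrow^2$. ∎

## 4. Properties of the Flat-Band Interacting Hamiltonian

Only Assumption 1 is used in this section.

### 4.1. Propagation along paths

Fix $x_0\in\mathcal X_0$ in cell $0$. In the graph of Assumption 1, choose paths from $x_0$ to the other sites of $\mathcal X_0$ in its cell and to its translates in the adjacent cells. Let $\mathcal E$ be the set of all translates of their edges.

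Concatenating these paths along monotone lattice paths gives a translation covariant family of paths $\pi(x,y)=(z_0=x,\dots,z_m=y)$ in $\mathcal E$. They satisfy $m\le C(1+|x-y|)$ and $|z_i-x|\ge ci-C$. They stay within distance $C$ of the box spanned by $x$ and $y$.

For $x\in\mathcal X_0$, let $\hat a_{x\sigma}$ annihilate the unit vector $e_x^\sigma/\|e_x^\sigma\|$. Let $G_{xy}$ be the value of $\{\hat a_{x\sigma},\hat a^\dagger_{y\sigma}\}$ at $\Phi=0$, and define

$$\hat E_{xy}=\sum_\sigma\hat a^\dagger_{x\sigma}\hat a_{y\sigma}-G_{yx},\qquad\|\hat E_{xy}\|\le3.$$

Exact ground states are annihilated by transfer operators of this kind [SRML]. We need a quantitative statement.

**Lemma 4.1.** *Let $\psi$ be a unit vector and $x,y\in\mathcal X_0$.*

1. *If $\Phi=0$, then $\|\hat E_{yx}\psi\|\le C(1+|x-y|)^2\sum_{z\in\pi(x,y)}\|\hat\rho_z\psi\|$.*
2. *For any $\Phi$, any fixed $\ell\ge1$, and $|x-y|\le L/4$,*
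$$\|\hat E_{yx}\psi\|\le C_\ell\sum_{z\in\pi(x,y)}\|\hat\rho_z\psi\|+Ce^{-c\ell}+C_\ell e^{-cL}.$$

*Proof.* At $\Phi=0$ we have $\hat\rho_x=\|e_x^\sigma\|^2\hat E_{xx}$ and

$$[\hat E_{xy},\hat E_{zw}]=G_{yz}\hat E_{xw}-G_{wx}\hat E_{zy}.$$

In particular,

$$G_{xy}\hat E_{xy}=\tfrac12[\hat E_{xx},\hat E_{yy}]+\tfrac12[\hat E_{xx},[\hat E_{xx},\hat E_{yy}]]+|G_{xy}|^2\hat E_{xx}.$$

On $\mathcal E$ we have $|G_{xy}|\ge c$, and therefore

$$\|\hat E_{xy}\psi\|\le C(\|\hat\rho_x\psi\|+\|\hat\rho_y\psi\|). \tag{4.1}$$

For a longer path, apply $\hat E_{xz}=[\hat E_{xy},\hat E_{yz}]+G_{zx}\hat E_{yy}$ with $y$ its midpoint. The constant $A_m$ for paths of at most $m$ edges satisfies $A_m\le3A_{\lceil m/2\rceil}+C$. Thus $A_m\le Cm^2$, which proves (1).

For general $\Phi$ and sites within distance $L/2$, the anticommutators equal $G_{xy}+O(e^{-cL})$. The identities above then hold up to $O(e^{-cL})$. We use them for the first $\ell$ edges of $\pi(x,y)$.

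For a later edge $(z,z')$, choose $|\zeta|=1$ with $\zeta G_{zz'}>0$, and set

$$\hat b_\sigma^\dagger=\frac{\hat a^\dagger_{z\sigma}+\zeta\hat a^\dagger_{z'\sigma}}{\sqrt{2+2|G_{zz'}|}},\qquad \hat Y=\exp\Big(i\pi\Big(\sum_\sigma\hat b_\sigma^\dagger\hat b_\sigma-1\Big)\Big).$$

The exponent is a combination of $\hat E_{zz},\hat E_{zz'},\hat E_{z'z},\hat E_{z'z'}$ with bounded coefficients. So (4.1) gives

$$\|(\hat Y^*-1)\psi\|\le C(\|\hat\rho_z\psi\|+\|\hat\rho_{z'}\psi\|+e^{-cL}).$$

Up to $O(e^{-cL})$, conjugation by $\hat Y$ is the reflection that sends $\hat a^\dagger_{z\sigma}$ to $-\zeta\hat a^\dagger_{z'\sigma}$. It changes $\hat a_{x\sigma}$ by $O(e^{-c|z-x|})$. Hence $\hat Y\hat E_{zx}\hat Y^*=-\zeta\hat E_{z'x}+O(e^{-c|z-x|})$, and

$$\|\hat E_{z'x}\psi\|\le\|\hat E_{zx}\psi\|+C\big(\|\hat\rho_z\psi\|+\|\hat\rho_{z'}\psi\|+e^{-c|z-x|}\big).$$

Summing over the later edges proves (2). ∎

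### 4.2. Slowly varying observables

Fix $\Phi$. A *test field* is a function $f:\mathbb R^d\to\mathbb C^{2\times2}$ whose $(\sigma,\sigma')$ entry is a finite combination of the exponentials $e^{i\xi\cdot t}$ with $\xi\in\Phi_\sigma-\Phi_{\sigma'}+2\pi\mathbb Z^d$. Put $\langle f,f'\rangle=\int_{[0,1]^d}\operatorname{tr}f^*f'$, and let $\mathcal Q$ be the Fourier multiplier $Q(\xi)$. On $\mathcal W$ define

$$T_f=Pf(r/L)P,\qquad \mathcal LZ=\sum_{x\in\Lambda}[p_x,[p_x,Z]].$$

Since $\|[P,f(r/L)]\|\le C/L$, a Riemann sum gives

$$\operatorname{tr}T_f^*T_{f'}=N\big(\langle f,f'\rangle+O(1/L)\big). \tag{4.2}$$

The next lemma adds a corrector to $T_f$, as in periodic homogenization.

**Lemma 4.2.** *There is a linear map $f\mapsto Z_f$ with $Z_{f^*}=Z_f^*$ such that, in operator norm,*

$$Z_f=T_f+O(L^{-1}),\qquad \mathcal LZ_f=\frac{2}{ML^2}T_{\mathcal Qf}+O(L^{-3}). \tag{4.3}$$

*If $f=f^*$ and $Z$ is $Z_f$ or $T_f$, then*

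$$[p_x,Z]=L^{-1}\sum_\sigma\big(|e_x^\sigma\rangle\langle g_x^\sigma|-|g_x^\sigma\rangle\langle e_x^\sigma|\big), \tag{4.4}$$

*where the vectors $g_x^\sigma$ are uniformly bounded and exponentially localized at $x$. The constants are uniform for $f$ in a bounded subset of a finite-dimensional space.*

*Proof.* We first work on the infinite lattice. For $Z=PZP$ we have $p_xZp_x=Z_{xx}p_x$, so

$$\mathcal LZ=BZ+ZB-2\sum_xZ_{xx}p_x. \tag{4.5}$$

For a bounded function $\varphi$ on $\mathcal X_0$, let

$$Z^\varphi=2\int_0^\infty e^{-tB}P\kappa\varphi Pe^{-tB}dt.$$

Then $BZ^\varphi+Z^\varphi B=2P\kappa\varphi P$ and $\kappa_xZ^\varphi_{xx}=\sum_yJ_{xy}\varphi_y$. For $\varphi=1$ we get $Z^1=P$, so $\sum_yJ_{xy}=\kappa_x^2$. Therefore

$$\mathcal LZ^\varphi=2P(\mathcal D\varphi)P,\qquad(\mathcal D\varphi)_x=\kappa_x^{-1}\sum_yJ_{xy}(\varphi_x-\varphi_y).$$

On functions with $\varphi_{x+a}=e^{iq\cdot a}\varphi_x$, the operator $\mathcal D$ is a finite matrix, analytic in $q$. It is self-adjoint for the weights $\kappa_x$, which sum to $M$ over a cell. Its quadratic form is $\frac12\sum_{r_x=0}\sum_yJ_{xy}|\varphi_x-\varphi_y|^2$, and at $q=0$ its kernel consists of the constants.

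For small $q$, the lowest eigenvalue $\mu(q)$ is thus simple. Its eigenfunction, normalized by $\varphi_q(x_0)=1$, has the form $\varphi_q=e^{iq\cdot r}(1+i\chi_q+O(|q|^2))$, with $\chi_q$ periodic and linear in $q$. Also $\varphi_{-q}=\bar\varphi_q$. Minimizing the quadratic form over functions of this type gives $\mu(q)=Q(q)/M+O(|q|^3)$.

Since $\varphi_q(z)=e^{iq\cdot r_x}+O(|q|(1+|z-x|))$,

$$Z^{\varphi_q}_{yx}=e^{iq\cdot r_x}P_{yx}+O(|q|e^{-c|x-y|}). \tag{4.6}$$

The kernels of $P\varphi_qP$ and $Pe^{iq\cdot r}P$ satisfy the same estimate.

Define $Z_f$ by replacing each exponential $e^{i\xi\cdot t}$ in $f$ by $Z^{\varphi_{\xi/L}}$. On the torus, (4.5) holds for these operators up to $O(e^{-cL})$. This proves (4.3).

Finally, (4.6) gives $Ze_x^\sigma=\sum_{\sigma'}f_{\sigma'\sigma}(r_x/L)e_x^{\sigma'}+L^{-1}g_x^\sigma$. The first term cancels in $[p_x,Z]$ when $f=f^*$, which proves (4.4). ∎

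Choose an orthonormal basis $f_1,f_2,\dots$ of Hermitian test fields, where $f_i$ contains only the frequencies $\pm\xi_i$. Start with $f_1=\operatorname{diag}(1,0)$ and $f_2=\operatorname{diag}(0,1)$, and order the rest so that $\lambda_i=Q(\xi_i)$ is nondecreasing. Set $\hat m_i=N^{-1}d\Gamma(T_{f_i})$. For fixed $i,i'$,

$$\|\hat m_i\|\le C,\qquad\|[\hat m_i,\hat m_{i'}]\|\le C/N,\qquad\|[\hat\rho_x,\hat m_i]\|\le C/(NL). \tag{4.7}$$

### 4.3. Low-energy states are locally ferromagnetic

**Lemma 4.3.** *Let $\psi_L$ be unit vectors with $\langle\hat H_{FBI}(\Phi)\rangle\le CL^{d-2}$. There are numbers $\epsilon_K\to0$ such that*

$$\liminf_{L\to\infty}\sum_{i\le K}\langle\hat m_i^2\rangle\ge1-\epsilon_K.$$

*Proof.* Let $\eta\ge0$ be an even Schwartz function of integral one whose Fourier transform $\tilde\eta$ has compact support. Then $\tilde\eta\le1$. It suffices to bound $\sum_i\tilde\eta(\xi_i/R)\langle\hat m_i^2\rangle$ from below for large $R$.

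Pass to the basis of complex exponentials and use Poisson summation. The resulting phases are absorbed by $e^\sigma_{y+Lm}=e^{-i\Phi_\sigma\cdot m}e^\sigma_y$. Up to $O(e^{-cL})$, the sum equals

$$N^{-2}\sum_{x\in\Lambda\cap\mathcal X_0}\ \sum_{y\in\mathcal X_0}R^d\eta\Big(\frac{R(r_x-r_y)}L\Big)\kappa_x\kappa_y\langle\hat S_{xy}\rangle,\qquad \hat S_{xy}=\sum_{\sigma,\sigma'}\hat a^\dagger_{x\sigma}\hat a_{x\sigma'}\hat a^\dagger_{y\sigma'}\hat a_{y\sigma}.$$

The total weight tends to $1$. The weighted mean of $|x-y|/L$ is at most $C/R+o(1)$. In particular, the pairs with $|x-y|>L/4$ contribute $O(1/R)+o(1)$.

For the other pairs, the anticommutation relations give

$$\hat S_{xy}=1+\hat E_{xx}-\hat E_{xy}\hat E_{yx}+O(e^{-c|x-y|}).$$

By Cauchy–Schwarz, the average of $\|\hat\rho_z\psi_L\|$ over the translates of any site $z$ is at most $C/L$. Average Lemma 4.1(2) over translations of the pair $(x,y)$. The weighted sum is then at least $1-C_\ell/R-Ce^{-c\ell}-o(1)$. Choose first $\ell$ and then $R$ large. ∎

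## 5. The Ground State Energy in a Magnetic Flux

We now give the rigorous versions of Results 1 and 2. Put

$$\omega(\Phi)=\min_{m\in\mathbb Z^d}Q(\Phi-\pi m),\qquad\omega_-(\Phi)=\min\Big\{\omega(\Phi),\ \min_{m\ne0}Q(\pi m)\Big\}.$$

Both functions vanish exactly on $\pi\mathbb Z^d$, and they agree in a neighborhood of this set. They agree everywhere if $Q(q)=a|q|^2$ and $d\le4$.

**Theorem 1** (Projected model). *Suppose that Assumption 1 holds. Fix $\Phi$, and let $L\to\infty$ with $0\le k\le N$ and $k/N\to\nu$. Then $e(2k,0)=0$, and every limit point of $L^{2-d}e(2k,\Phi)$ lies in*

$$\big[\,4\nu(1-\nu)\,\omega_-(\Phi),\ \ 4\nu(1-\nu)\,\omega(\Phi)\,\big].$$

*The lower bound also holds for $e(j,\Phi)$ whenever $j/2N\to\nu$.*

**Theorem 2** (Hubbard model). *Suppose that Assumptions 1 and 2 hold. There are $U_0,C,c>0$, depending only on $h$, such that the following holds for $0<U\le U_0$. With $\Phi$ and $k$ as in Theorem 1, every limit point of $L^{2-d}\big(E(2k,\Phi)-E(2k,0)\big)$ lies in*

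$$\big[\,4U(1-CU)\,\nu(1-\nu)\,\omega_-(\Phi),\ \ 4U(1+CU)\,\nu(1-\nu)\,\omega(\Phi)\,\big].$$

*Moreover, for large $L$, the energy $E(2k,0)=E_*$ is independent of $k$ and is simple in its particle number sector. For odd $j$ we have $E(j,0)\ge E_*+cU$.*

## 6. Proof of Theorem 1

At $\Phi=0$, every $\hat\rho_x$ annihilates the multiplet of pseudospin $N/2$. Hence $e(2k,0)=0$.

### 6.1. The upper bound

Choose $\xi\in2\Phi+2\pi\mathbb Z^d$ with $Q(\xi)=4\omega(\Phi)$. Let $f$ have the single entry $f_{\uparrow\downarrow}=e^{i\xi\cdot t}$, and let $Z=Z_f$. By (4.2) and (4.3),

$$\sum_x\|[p_x,Z]\|_2^2=\operatorname{tr}Z^*\mathcal LZ=2L^{d-2}(Q(\xi)+o(1)).$$

As a map from $P\ell^2_{-\Phi}$ to $P\ell^2_\Phi$, the operator $Z$ has singular values $1+O(1/L)$. Let $Y$ be its unitary polar factor, so that $Y+Y^*=\operatorname{sgn}(Z+Z^*)$. On the spectrum of $Z+Z^*$, the sign function has Lipschitz constant $1+O(1/L)$. Computing in an eigenbasis gives

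$$\|[p_x,Y]\|_2\le(1+C/L)\|[p_x,Z]\|_2.$$

Let $\psi$ be the normalized state obtained by applying $d\Gamma(Y)^k$ to the filled $\downarrow$ band. It has $k$ electrons of each spin. For every $a$, the operator $d\Gamma(YaY^*\oplus a)-\operatorname{tr}a$ commutes with $d\Gamma(Y)$ and annihilates the filled band. Therefore

$$\hat\rho_x\psi=d\Gamma(b_x\oplus0)\psi,\qquad b_x=p_x^\uparrow-Yp_x^\downarrow Y^*.$$

In an eigenbasis of $b_x$, the occupied $\uparrow$ orbitals form a uniformly random subset of size $k$. Hence

$$\|\hat\rho_x\psi\|^2=\frac{k(N-k)}{N(N-1)}\|b_x\|_2^2+\frac{k(k-1)}{N(N-1)}(\operatorname{tr}b_x)^2.$$

Here $\|b_x\|_2=\|[p_x,Y]\|_2$ and $\operatorname{tr}b_x=O(e^{-cL})$. Summing over $x$ gives $e(2k,\Phi)\le L^{d-2}(\nu(1-\nu)Q(\xi)+o(1))$.

### 6.2. A lower bound by one-body expectations

**Lemma 6.1.** *Let $\psi$ be a unit vector with one-body reduced density matrix $\gamma$ on $\mathcal W$. For every $K$,*

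$$L^{2-d}\langle\hat H_{FBI}\rangle\ge\frac12\sum_{i\le K}\lambda_i\langle\hat m_i\rangle^2-C_K\Big(\frac{\operatorname{tr}\gamma(1-\gamma)}N\Big)^{1/2}-\frac{C_K}L.$$

*Proof.* Put $f=\sum_{i\le K}\langle\hat m_i\rangle f_i$ and $Z=Z_f$. Let $a_x$ be the Hermitian operator $\sqrt{-1}\,[p_x,Z]$. Then

$$\operatorname{tr}\gamma\mathcal LZ\le\sum_x\big|\langle[\hat\rho_x,d\Gamma(a_x)]\rangle\big|\le2\langle\hat H_{FBI}\rangle+\sum_x\operatorname{Var}_\psi d\Gamma(a_x). \tag{6.1}$$

Let $\gamma'$ be the spectral projector of $\gamma$ onto $(\frac12,1]$. In the Slater determinant defined by $\gamma'$, the variance of $d\Gamma(a_x)$ is $\|(1-\gamma')a_x\gamma'\|_2^2\le\frac12\|a_x\|_2^2$.

We compare $\psi$ with this determinant. For any $u$, the operators $\hat c((1-\gamma')u)$ and $\hat c^\dagger(\gamma'u)$ annihilate the determinant. Applied to $\psi$, they give vectors of squared norm at most $2\langle u,\gamma(1-\gamma)u\rangle$.

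Using (4.4), write $d\Gamma(a_x)$ and its square in normal order with respect to $\gamma'$. The constant terms are the expectations in the determinant. Every other term has one of the above annihilators on the right, or its adjoint on the left. Thus

$$\operatorname{Var}_\psi d\Gamma(a_x)\le\tfrac12\|a_x\|_2^2+C_KL^{-2}\sum_{u\in\{e_x^\sigma,g_x^\sigma\}}\langle u,\gamma(1-\gamma)u\rangle^{1/2}.$$

Exponential localization gives $\sum_x\sum_u|u\rangle\langle u|\le C_K$. By Cauchy–Schwarz, the error terms sum to at most $C_KL^{-2}(N\operatorname{tr}\gamma(1-\gamma))^{1/2}$.

Finally, $\sum_x\|a_x\|_2^2=\operatorname{tr}Z\mathcal LZ$. By (4.2) and (4.3), both $\operatorname{tr}Z\mathcal LZ$ and $\operatorname{tr}\gamma\mathcal LZ$ equal

$$2L^{d-2}\Big(\sum_{i\le K}\lambda_i\langle\hat m_i\rangle^2+O(1/L)\Big).$$

Inserting these estimates into (6.1) proves the lemma. ∎

### 6.3. The lower bound

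Let $\psi$ be a ground state with $j$ electrons and definite $k_\uparrow,k_\downarrow$. Passing to a subsequence, we may assume $e(j,\Phi)\le CL^{d-2}$. Since $\sum_x\hat\rho_x=k_\uparrow-k_\downarrow$, Cauchy–Schwarz gives $|k_\uparrow-k_\downarrow|\le CL^{d-1}$. Hence on $\psi$,

$$\hat m_1=\nu+o(1),\qquad\hat m_2=1-\nu+o(1). \tag{6.2}$$

The other expectations $\langle\hat m_i\rangle$ may vanish by symmetry. We therefore localize $\psi$ in the variables $\hat m_i$ before applying Lemma 6.1.

Fix $K'>K\ge3$ and $s>0$, and take a real $\vartheta\in C_c^\infty(-s,s)$ with $\int\vartheta^2=1$. For $t\in\mathbb R^{K'}$ put

$$\hat\Theta(t)=\vartheta(\hat m_1-t_1)\cdots\vartheta(\hat m_{K'}-t_{K'}).$$

Then $\int\hat\Theta^*\hat\Theta\,dt=1$, and $\hat\Theta$ vanishes outside a fixed bounded set. Let $\langle\cdot\rangle_t$ be the expectation in the normalized state $\hat\Theta(t)\psi$. Let $\mathbb E$ be the average with respect to the probability measure $\|\hat\Theta(t)\psi\|^2dt$.

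The Fourier representation of $\vartheta$ gives $\|[\hat A,\vartheta(\hat m_i-t_i)]\|\le C\|[\hat A,\hat m_i]\|$. By (4.7), $\|[\hat\rho_x,\hat\Theta]\|\le C/(NL)$. The triangle inequality then yields

$$\big(\mathbb E\langle\hat H_{FBI}\rangle_t\big)^{1/2}\le e(j,\Phi)^{1/2}+CL^{-d/2-1}. \tag{6.3}$$

Similarly, $\mathbb E\langle\hat m_i^2\rangle_t=\langle\hat m_i^2\rangle+o(1)$. Commuting the $i$th factor to the left gives $\|(\hat m_i-t_i)\hat\Theta\psi\|\le s\|\hat\Theta\psi\|+C/N$. Therefore

$$\mathbb E\langle\hat m_i\rangle_t^2\ge\langle\hat m_i^2\rangle-s^2-o(1),\qquad i\le K'. \tag{6.4}$$

The operator $\hat\Theta$ commutes with $\hat m_1+\hat m_2$. So the density matrices of the localized states satisfy $\operatorname{tr}\gamma_t=N+o(N)$. Bessel's inequality and (4.2) give $\operatorname{tr}\gamma_t^2\ge N\sum_{i\le K'}\langle\hat m_i\rangle_t^2-o(N)$. By (6.4) and Lemma 4.3,

$$N^{-1}\,\mathbb E\operatorname{tr}\gamma_t(1-\gamma_t)\le\epsilon_{K'}+K's^2+o(1).$$

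Now average Lemma 6.1 over $t$. Jensen's inequality, (6.2)–(6.4) and Lemma 4.3 give

$$\liminf L^{2-d}e(j,\Phi)\ge\frac{\lambda_3}2\big(1-\nu^2-(1-\nu)^2-\epsilon_K-Ks^2\big)-C_K(\epsilon_{K'}+K's^2)^{1/2}.$$

Let $s\to0$, then $K'\to\infty$, and then $K\to\infty$. The right side tends to $\lambda_3\nu(1-\nu)$.

The frequencies of $f_3,f_4,\dots$ are the nonzero elements of $2\pi\mathbb Z^d$ and the elements of $\pm2\Phi+2\pi\mathbb Z^d$. Hence $\lambda_3=4\omega_-(\Phi)$. ∎

## 7. Proof of Theorem 2

Finite-order perturbation theory leaves errors proportional to $L^d$, which would swamp (1.1). We prove instead that the error is small relative to the FBI Hamiltonian itself.

**Proposition 7.1.** *For small $U$ and large $L$ there is a number $E_*$ with the following property. For each $\Phi$ there is a unitary $\hat W$, conserving both particle numbers, such that*

$$\pm\big(\hat W^*\hat H\hat W-E_*-\hat H_{ex}-U\hat H_{FBI}\big)\le CU\big(\hat H_{ex}+U\hat H_{FBI}\big)+CL^{-2}. \tag{7.1}$$

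*At $\Phi=0$ the term $CL^{-2}$ can be omitted.*

We use the spectral flow of [HW, BMNS] and the telescoping argument of [BH, MZ]. Those works concern gapped systems. Here a gap is needed only in the sector of $\Omega$, and pseudospin symmetry covers the other sectors.

### 7.1. Quasi-local operators and the flow

Since $\varepsilon P\varepsilon=P$, Assumption 1 places $\mathcal X_0$ in one sublattice. In Bloch form, write $h=\begin{pmatrix}0&S^*\\S&0\end{pmatrix}$ with that sublattice first. Then $S$ is surjective and $\ker S=\operatorname{ran}P$.

The columns of $2^{-1/2}\binom{\pm S^*(SS^*)^{-1/2}}{1}$ are analytic frames for $P_\pm$. So the Chern numbers of $P$ vanish. For $d\le3$, an analytic periodic family of projectors with vanishing Chern numbers has an analytic periodic orthonormal frame [P, BP].

We obtain an orthonormal basis of exponentially localized Wannier functions $w_{r,\alpha}$, each in the range of $P_-$, $P$ or $P_+$. Their periodizations $\sum_xw_{r,\alpha}(x)\delta_x^\theta$ form an orthonormal basis of $\ell^2_\theta$. In this section, supports refer to these modes, and $|r-r'|$ is the distance on the torus.

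Let $\hat X_r$ count the particles in $P_+$ and the holes in $P_-$ in cell $r$. Then $\hat H_{ex}\ge\Delta\sum_r\hat X_r$.

For an even operator $\hat A$, let $\mathbb E_{r,\ell}\hat A$ be its average under conjugation by the Majorana monomials outside the ball $|r'-r|\le\ell$. This is the Hilbert–Schmidt projection onto operators supported in the ball. It is a contraction in operator norm and commutes with the on-site symmetries. Put

$$\|\hat A\|_{r,p}=\|\hat A\|+\sup_{\ell\ge0}(1+\ell)^p\|\hat A-\mathbb E_{r,\ell}\hat A\|.$$

Let $\iota_r$ identify the Fock space at flux $0$ with that at flux $\Phi$, by matching the Wannier modes of a fundamental domain centered at $r$. A family $\hat A_r(\Phi)$ that conserves both particle numbers is *quasi-local* if, for every $p$,

$$\|\hat A_r(\Phi)\|_{r,p}\le C_p,\qquad\|\iota_r^*\hat A_r(\Phi)\iota_r-\hat A_r(0)\|\le C_pL^{-p}. \tag{7.2}$$

The second bound then also holds with $\iota_{r'}$ in place of $\iota_r$ when $|r-r'|\le L/4$. Indeed, within distance $L/8$ of $r$, the two identifications differ by one constant phase for each $\sigma$.

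The operators $\hat V_r,\hat F_r,\hat X_r$ and the hopping terms attached to cell $r$ are quasi-local. Their expansions in Wannier modes converge exponentially, and $\Phi$ affects only exponentially small terms.

Let $\hat H_u=d\Gamma(h\oplus h)+u\sum_r\hat V_r$ and $\tau_t^u(\hat A)=e^{it\hat H_u}\hat Ae^{-it\hat H_u}$. Fix a real even Schwartz function $\phi$ of integral one, with Fourier transform supported in $(-\Delta/4,\Delta/4)$. Define

$$\mathcal F_u(\hat A)=\int\phi(t)\tau_t^u(\hat A)\,dt,\qquad\mathcal G_u(\hat A)=\int\phi(t)\int_0^t\tau_s^u(\hat A)\,ds\,dt.$$

Let $\hat W_u$ solve $\partial_u\hat W_u=i\sum_r\mathcal G_u(\hat V_r)\hat W_u$ with $\hat W_0=1$. Since $i[\hat H_u,\mathcal G_u(\hat A)]=\mathcal F_u(\hat A)-\hat A$, we have for every $\Phi$

$$\hat W_U^*\hat H_U\hat W_U=\hat H_0+\int_0^U\sum_r\hat T_r(u)\,du,\qquad\hat T_r(u)=\hat W_u^*\mathcal F_u(\hat V_r)\hat W_u. \tag{7.3}$$

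**Lemma 7.2.** *The family $\hat T_r(u)$ is quasi-local, uniformly in $u\in[0,1]$. Moreover, $\|\hat T_r(u)-\hat T_r(0)\|_{r,p}\le C_pu$.*

The proof is in Appendix A.

### 7.2. Domination by the sum of squares

Put $\beta_{rr'}=(1+|r-r'|)^{-2d-2}$.

**Lemma 7.3.** *Let $\Phi=0$, and let $\hat A$ be even and Hermitian. There is $p$, depending only on $d$, such that:*

1. *If $\hat A$ commutes with pseudospin and $\hat A\Omega=0$, then $\pm\hat A\le C\|\hat A\|_{r,p}\sum_{r'}\beta_{rr'}(\hat X_{r'}+\hat F_{r'})$.*
2. *If $\hat A$ vanishes on $\ker\hat H_{ex}$, then $\pm\hat A\le C\|\hat A\|_{r,p}\sum_{r'}\beta_{rr'}\hat X_{r'}$.*

*Proof.* (1) Let $w_1,\dots,w_b$ be the flat Wannier orbitals in the ball of radius $\ell$ about $r$. Let $\hat\Pi_\ell$ project onto the states in which all $\hat X_{r'}$ in the ball vanish and these orbitals have total pseudospin $b/2$. The projectors $\hat\Pi_\ell$ decrease with $\ell$.

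Put $\hat E^{ij}=\sum_\sigma\hat c_\sigma^\dagger(w_i)\hat c_\sigma(w_j)-\delta_{ij}$. The operator $\sum_{i,j}(\hat E^{ij})^*\hat E^{ij}$ conserves the occupation of each orbital. It is at least $1$ if some occupation differs from $1$. Otherwise it equals $2[\frac b2(\frac b2+1)-s(s+1)]$ on pseudospin $s$. Consequently

$$1-\hat\Pi_\ell\le\sum_{|r'-r|\le\ell}\hat X_{r'}+\sum_{i,j}(\hat E^{ij})^*\hat E^{ij}.$$

We have $\hat E^{ij}=\sum_{x,y}w_i(x)\overline{w_j(y)}\,\|e_x^\sigma\|\|e_y^\sigma\|\hat E_{xy}$, with exponentially decaying coefficients. Lemma 4.1(1) and Cauchy–Schwarz bound the last sum by $C(1+\ell)^{p_0}\sum_{r'}e^{-c(|r'-r|-\ell)_+}\hat F_{r'}$ for some $p_0=p_0(d)$. With $p_1=p_0+2d+2$, it follows that

$$1-\hat\Pi_\ell\le C(1+\ell)^{p_1}\sum_{r'}\beta_{rr'}(\hat X_{r'}+\hat F_{r'}). \tag{7.4}$$

Let $\hat A_\ell=\mathbb E_{r,\ell}\hat A$ and $\delta_\ell=\|\hat A-\hat A_\ell\|$. In the Fock space of the ball, the range of $\hat\Pi_\ell$ is an irreducible multiplet. By Schur's lemma, $\hat\Pi_\ell\hat A_\ell^2\hat\Pi_\ell$ is a multiple of $\hat\Pi_\ell$. Since $\hat\Pi_\ell\Omega=\Omega$,

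$$\|\hat A_\ell\hat\Pi_\ell\|=\|\hat A_\ell\Omega\|\le\delta_\ell. \tag{7.5}$$

Thus $\hat Y_\ell=(1-\hat\Pi_\ell)\hat A_\ell(1-\hat\Pi_\ell)$ satisfies $\|\hat Y_\ell-\hat A\|\le3\delta_\ell$. With $\hat Y_{-1}=0$, we have the finite sum $\hat A=\sum_{\ell\ge0}(\hat Y_\ell-\hat Y_{\ell-1})$. Each summand is Hermitian and vanishes on the range of $\hat\Pi_\ell$. Hence

$$\pm(\hat Y_\ell-\hat Y_{\ell-1})\le C\|\hat A\|_{r,p}(1+\ell)^{-p}(1-\hat\Pi_\ell).$$

Take $p=p_1+2$, use (7.4), and sum over $\ell$.

(2) Now let $\hat\Pi_\ell$ impose only that the $\hat X_{r'}$ in the ball vanish. Every vector in its local range extends, by a tensor product, to a vector in $\ker\hat H_{ex}$. So again $\|\hat A_\ell\hat\Pi_\ell\|\le\delta_\ell$. The rest is unchanged, with $1-\hat\Pi_\ell\le\sum_{|r'-r|\le\ell}\hat X_{r'}$. ∎

### 7.3. Proof of Proposition 7.1

*Zero flux.* Let $\mathcal S$ be the sector with the same two particle numbers as $\Omega$. On $\mathcal S$, the operator $\hat H_0$ has the unique ground state $\Omega$ and a gap of at least $\Delta$. Suppose for now that, for all $u\le U$, the ground state of $\hat H_u|_{\mathcal S}$ is simple and has a gap of at least $\Delta/4$.

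By the choice of $\phi$, each $\hat T_r(u)$ commutes with the ground state projector of $\hat W_u^*\hat H_u\hat W_u|_{\mathcal S}$. By (7.3), so does the $u$-derivative of this Hamiltonian. The projector therefore has zero derivative and remains $|\Omega\rangle\langle\Omega|$. In particular, $\hat T_r(u)\Omega=t_r(u)\Omega$ for real numbers $t_r(u)$.

Put $E_*=E_-(0)+\sum_r\int_0^Ut_r(u)\,du$ and $\hat W=\hat W_U$. The operator in parentheses on the left of (7.1) is $\sum_r\hat R_r$, where

$$\hat R_r=U\big(\hat T_r(0)-t_r(0)-\hat F_r\big)+\int_0^U\big(\hat T_r(u)-t_r(u)-\hat T_r(0)+t_r(0)\big)du.$$

The operator $\hat T_r(0)=\mathcal F_0(\hat V_r)$ preserves $\ker\hat H_{ex}$, and acts there as the compression of $\hat V_r$. By Lemma 3.1, the first term of $\hat R_r$ vanishes on this kernel.

The second term commutes with pseudospin and annihilates $\Omega$. By Lemma 7.2, its norm $\|\cdot\|_{r,p}$ is $O(U^2)$. The two parts of Lemma 7.3 give

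$$\pm\hat R_r\le CU\sum_{r'}\beta_{rr'}(\hat X_{r'}+U\hat F_{r'}). \tag{7.6}$$

Summing over $r$ proves (7.1) without the term $CL^{-2}$.

Choose $U_0\le1$ with $CU_0\le\frac12$ in (7.1). For $U\le U_0$, that inequality shows that the gap on $\mathcal S$ is at least $\Delta/2$. The gap is continuous in the coupling, so it cannot reach $\Delta/4$ for a first time in $[0,U_0]$. This justifies our supposition.

*General flux.* Define $\hat R_r(\Phi)$ by the same formula, keeping the zero-flux numbers $t_r(u)$. Conjugate (7.6) by $\iota_r$. By (7.2), the left side and the terms with $|r-r'|\le L/4$ become their counterparts at flux $\Phi$, up to errors smaller than any power of $1/L$. The remaining terms have total norm $O(L^{-d-2})$.

Sum over $r$, and use (7.3) and $E_-(\Phi)=E_-(0)+O(e^{-cL})$. This proves (7.1). ∎

### 7.4. Conclusion

Let $\Phi=0$. Apply (7.4) with the ball equal to the whole torus. It shows that the kernel of $\hat H_{ex}+U\hat H_{FBI}$ is the pseudospin multiplet of $\Omega$. This multiplet has exactly one state for each electron number $2N_-+2k$, $0\le k\le N$. By (7.1), $E(2k,0)=E_*$, and this eigenvalue is simple.

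The eigenvalues of $\hat\rho_x$ are $0$ and $\pm\operatorname{tr}p_x^\sigma$, so $\hat H_{FBI}\ge\pm c\sum_x\hat\rho_x$. If the electron number is odd, then either some $\hat X_r$ is nonzero or $\sum_x\hat\rho_x$ is an odd integer. This gives $E(j,0)\ge E_*+cU$ for odd $j$.

Now fix $\Phi$, and let $e'$ be the minimum of $\hat H_{ex}+U\hat H_{FBI}$ with $2N_-+2k$ electrons. Then $e'\le Ue(2k,\Phi)\le CL^{d-2}$. A minimizer can be chosen with a definite number $j$ of flat-band electrons. It satisfies $|j-2k|\le e'/\Delta=o(N)$ and $e'\ge Ue(j,\Phi)$.

Both bounds of Theorem 1 therefore hold for $e'/U$. Finally, (7.1) gives $|E(2k,\Phi)-E_*-e'|\le CUe'+CL^{-2}$. ∎

## 8. Applications of Theorems 1 and 2

### 8.1. The quantum metric and the Chern number

Under uniform pairing, $B=\kappa P$ and $J_{xy}=\kappa|P_{xy}|^2$. The minimizer in (2.4) can be chosen linear in $q$, say $\chi_\alpha=q\cdot\tau_\alpha$. Let $P(\mathbf k)$ be the Bloch projector computed with the orbitals placed at $r+\tau_\alpha$, and let $g_{ab}=\frac12\operatorname{tr}\partial_aP\,\partial_bP$ be its quantum metric. By Parseval's identity,

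$$Q(q)=\kappa\int_{[0,2\pi]^d}q\cdot g(\mathbf k)q\,\frac{d\mathbf k}{(2\pi)^d}.$$

This is the minimal quantum metric of [Hu]. In $d=2$, for any orbital positions, $\det\int g\,d\mathbf k\ge\pi^2\,\mathrm{Ch}(P)^2$ [PT]. Theorem 1 gives the following.

**Corollary 3.** *Suppose that Assumption 1 and uniform pairing hold, and that $0<\nu<1$. For $\Phi$ near $\pi\mathbb Z^d$, the projected Hubbard model satisfies (1.1) up to $o(L^{d-2})$, with*

$$D=8U\kappa\,\nu(1-\nu)\int g(\mathbf k)\frac{d\mathbf k}{(2\pi)^d}.$$

*In two dimensions, $\sqrt{\det D}\ge\frac2\pi U\kappa\,\nu(1-\nu)\,|\mathrm{Ch}(P)|$.*

### 8.2. The dimerized Lieb lattice

Let $d\in\{2,3\}$. The sites are the vertices of $\mathbb Z^d$ and the midpoints of its edges. The midpoint of $(r,r+\mathbf e_a)$ is joined to $r$ with amplitude $t_a>0$, and to $r+\mathbf e_a$ with amplitude $t_a'>0$. We assume $t_a\ne t_a'$ for some $a$. The hopping is real, spin-independent and between nearest neighbors. The two-dimensional model was studied in [J].

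**Theorem 4.** *The dimerized Lieb lattice satisfies Assumptions 1 and 2. Hence Theorem 2 applies to its attractive Hubbard model.*

*Proof.* Let $S$ be the hopping from midpoints to vertices. The symbol of $SS^*$ is

$$\sum_a|t_a+t_a'e^{i\mathbf k_a}|^2\ge\sum_a(t_a-t_a')^2>0.$$

This gives Assumption 2, with $\operatorname{ran}P=\ker S$ and $M=d-1$.

Let $Y$ be a connected component of the graph on all midpoints defined by $P_{xy}\ne0$. Then $1_Y$ commutes with $P$, so it preserves $\operatorname{ran}S^*$. For a vertex $b$, write $1_YS^*\delta_b=S^*v$ with $v\in\ell^2(\mathbb Z^d)$.

On every coordinate line that avoids $b$, we have $t_av(r)+t_a'v(r+\mathbf e_a)=0$. A two-sided geometric sequence in $\ell^2$ is zero, so $v$ vanishes on that line. Since $d\ge2$, every vertex other than $b$ lies on such a line.

Thus $v$ is a multiple of $\delta_b$, and $1_Y$ is constant on the midpoints adjacent to $b$. As $b$ is arbitrary, $Y$ contains all midpoints. ∎

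## Appendix A. Proof of Lemma 7.2

We use the Lieb–Robinson bound for fermions [NSY, Theorem 3.1] in the following form. Let $F(s)=e^{-as}(1+s)^{-b}$ with $a\ge0$ and $b>d$. Suppose that an even interaction, continuous in time, satisfies

$$\sum_{Z\ni r,r'}\|\Psi(Z,t)\|\le C_0F(|r-r'|).$$

Let $\hat A$ be even and supported in $X$, and let $\hat B$ be supported in a disjoint set $Y$. Then the Heisenberg evolution obeys

$$\|[\alpha_{t,s}(\hat A),\hat B]\|\le C\|\hat A\|\|\hat B\|\,e^{CC_0|t-s|}\sum_{r\in X,\,r'\in Y}F(|r-r'|). \tag{A.1}$$

By definition, $\|\hat A-\mathbb E_{r,\ell}\hat A\|$ is at most the largest norm of a commutator of $\hat A$ with a unitary supported outside the ball.

*Step 1: the dynamics.* The interaction of $\hat H_u$ satisfies the hypothesis with some $a>0$. Apply (A.1) to $\mathbb E_{r,\ell/2}\hat A$. This gives

$$\|(1-\mathbb E_{r,\ell})\tau^u_t(\hat A)\|\le2\|(1-\mathbb E_{r,\ell/2})\hat A\|+C\|\hat A\|\min\{1,e^{C|t|-c\ell}\}.$$

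Consequently

$$\|\tau_t^u(\hat A)\|_{r,p}\le C_p(1+|t|)^p\|\hat A\|_{r,p}. \tag{A.2}$$

Since $\phi$ is a Schwartz function, $\mathcal F_u(\hat V_r)$ and $\mathcal G_u(\hat V_r)$ satisfy the first bound in (7.2).

*Step 2: the flow.* Expand $\mathcal G_u(\hat V_r)$ using the differences $\mathbb E_{r,\ell}-\mathbb E_{r,\ell-1}$. This writes $\hat G_u=\sum_r\mathcal G_u(\hat V_r)$ as an interaction that satisfies the hypothesis with $a=0$ and every $b$. The argument of Step 1, with $b$ large, shows that conjugation by $\hat W_u\hat W_s^*$ is bounded in each norm $\|\cdot\|_{r,p}$ for $0\le s\le u\le1$. Hence $\|\hat T_r(u)\|_{r,p}\le C_p$.

*Step 3: the derivative.* Let $\hat B_{r'}$ satisfy the first bound in (7.2). Truncating both operators to disjoint balls gives

$$\|[\hat B_{r'},\hat A]\|\le C_p(1+|r-r'|)^{-p}\|\hat A\|_{r,p}. \tag{A.3}$$

To approximate $[\sum_{r'}\hat B_{r'},\hat A]$ in the ball of radius $\ell$, discard the terms with $|r'-r|>\ell/2$ using (A.3). In the other terms, truncate both factors at radius $\ell/2$. We obtain

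$$\Big\|\Big[\sum_{r'}\hat B_{r'},\hat A\Big]\Big\|_{r,p}\le C_p\|\hat A\|_{r,p+d+1}. \tag{A.4}$$

Now

$$\partial_u\hat T_r=\hat W_u^*\big(i[\mathcal F_u(\hat V_r),\hat G_u]+\partial_u\mathcal F_u(\hat V_r)\big)\hat W_u,$$

$$\partial_u\tau_t^u(\hat A)=i\int_0^t\tau^u_s\Big(\Big[\sum_{r'}\hat V_{r'},\tau^u_{t-s}(\hat A)\Big]\Big)ds.$$

By (A.2), (A.4) and Step 2, $\|\partial_u\hat T_r\|_{r,p}\le C_p$. Integrating in $u$ proves the last claim of the lemma.

*Step 4: the flux.* Transport all operators at flux $\Phi$ to zero flux by $\iota_r$. The terms of $\hat H_u(\Phi)-\hat H_u(0)$ centered within $L/4$ of $r$ are smaller than any power of $1/L$. Commutators with the other terms are controlled by (A.3). Duhamel's formula and (A.2) show that the two evolutions of $\hat V_r$ differ by at most

$$C_p(1+|t|)^{p+1}L^{d-p}$$

for every $p$. After integration against $\phi$, the families $\mathcal F_u(\hat V_r)$ and $\mathcal G_u(\hat V_r)$ satisfy the second bound in (7.2).

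Finally, let $\hat A$ be the zero-flux operator $\mathcal F_u(\hat V_r)$. Its conjugates by $\hat W_u(\Phi)$ and $\hat W_u(0)$ differ in norm by at most

$$\int_0^u\big\|[\hat G_s(\Phi)-\hat G_s(0),\ \hat W_s\hat W_u^*\hat A\hat W_u\hat W_s^*]\big\|\,ds,$$

where the unitaries in the integrand are taken at zero flux. Split the terms of $\hat G_s$ at distance $L/4$ as before, and use Step 2 and (A.3). The integral is smaller than any power of $1/L$. Thus $\hat T_r(u)$ is quasi-local. ∎
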